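\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage,bm}
\setenumerate[0]{label=(\alph*)}
\DeclareMathOperator{\Exp}{\mathbb{E}}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\frS}{\mathfrak{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{The Lemke Oliver--Soundararajan bias\\ for consecutive primes and sifted integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

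\begin{document}
\maketitle

\begin{abstract}
Lemke Oliver and Soundararajan conjectured an asymptotic formula, with two explicit secondary terms, for how often $r$ consecutive primes lie in prescribed residue classes. Their derivation from the Hardy--Littlewood conjecture is heuristic, since it discards all correlations of three or more integers. We prove that the formula follows from a uniform version of the Hardy--Littlewood conjecture, for every modulus and every pattern, and that it holds unconditionally for integers without small prime factors. Under the generalized Riemann hypothesis we also obtain their exponent $7/4$ in the error term up to an $\eps$, and we show that this exponent is best possible. The proof expands the pattern probability around a binomial random set and bounds the resulting moments through the overlaps of tuples of fractions.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

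The distribution of primes in residue classes is one of the oldest subjects of analytic number theory. Single primes are equidistributed among the reduced classes modulo $q$, but little is known about the classes of several consecutive primes. Shiu~\cite{Shiu} proved that every constant pattern occurs infinitely often, and Maynard~\cite{Maynard} that it occurs a positive proportion of the time. Computations show that different patterns occur with visibly different frequencies~\cite{ABGS,LOS}. In particular, a prime tends to avoid the class of its predecessor.

Lemke Oliver and Soundararajan~\cite{LOS} proposed a precise explanation. They count patterns by inclusion--exclusion, insert the Hardy--Littlewood conjecture, center the singular series, and keep only the terms that involve at most two integers. The last step is heuristic. It is motivated by the estimates of Montgomery and Soundararajan~\cite{MS} for sums of centered singular series over a cube $[1,h]^k$ with $k$ fixed. In the discarded sums, however, one point may be fixed, the others are ordered and lie in residue classes, and their number is unbounded.

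Sums of singular series have been studied intensively since then. Kuperberg~\cite{KupAP} considered them along arithmetic progressions. For odd $k$, the sums over a cube were bounded by Kuperberg~\cite{KupOdd} when $k=3$ and by Bloom and Kuperberg~\cite{BK} in general, and de la Bret\`eche~\cite{dlB} evaluated them for $k=3$. In another direction, uniform versions of the Hardy--Littlewood conjecture have been used to go beyond Gallagher's Poisson law~\cite{Gallagher} for primes in short intervals, see~\cite{BFT,KupLarge,Tao,Jha,Freiberg}. We know of no rigorous derivation of the secondary terms predicted in~\cite{LOS}.

This paper gives such a derivation. Our general result, Theorem~\ref{thm:meta}, concerns any random set with Hardy--Littlewood correlations. Here we state its two main consequences. The first is conditional, and the second is not.

\paragraph{Consecutive primes and their distribution}
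Fix integers $q\geq3$ and $r\geq2$, write $\phi=\varphi(q)$, and let $\cU$ be the set of integers coprime to $q$. A \emph{pattern} is a tuple $\bm a=(a_1,\dots,a_r)$ of elements of $\cU\cap[1,q]$. If $p_n$ is the $n$-th prime, let $\pi(x;q,\bm a)$ count the $p_n\leq x$ with $p_{n+i-1}\equiv a_i\pmod q$ for $1\leq i\leq r$. For a finite set $T\subset\Z$ occupying $\nu_p(T)$ classes modulo $p$, put
\[
\frS_q(T)=\prod_{p\nmid q}\Bigl(1-\frac{\nu_p(T)}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-|T|}.
\]

\begin{defn}\label{defn:HL}
\emph{Hypothesis $\mathrm{HL}(q)$} states that, uniformly over $T\subset\cU\cap[1,(\log x)^2]$ with $1\leq|T|\leq(\log\log x)^2$, the number of positive multiples $n\leq x$ of $q$ such that $n+t$ is prime for all $t\in T$ equals
\[
\frac{\frS_q(T)}q\int_2^x\Bigl(\frac q{\phi\log u}\Bigr)^{|T|}du+O\Bigl(x\exp\bigl(-(\log\log x)^3\bigr)\Bigr).
\]
\end{defn}

Apart from the congruence condition on $n$, this asks for less than the versions used in~\cite{KupLarge,Tao}, which allow larger sets and save a power of $x$.

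We now describe the constants of~\cite{LOS} in a form that suits our proof. The letters $c,c'$ always run over reduced classes modulo $q$, and $\chi$ runs over Dirichlet characters modulo $q$. For a function $\psi$ on $\Z/q\Z$ and reduced classes $a,b$, let
\[
\langle\psi\rangle_{a,b}=\sum_{c,c'}\Bigl(\one_{c=a}-\frac1\phi\Bigr)\Bigl(\one_{c'=b}-\frac1\phi\Bigr)\psi(c'-c),\qquad \eta(a,b)=\frac{1-\phi\,\one_{a=b}}2.
\]
Put
\[
A(s,\chi)=\prod_{p\nmid q}\Bigl(1-\frac{(1-\chi(p)p^{-s})^2}{(p-1)^2}\Bigr),\qquad
\sigma(0)=\frac\phi{2q}\Bigl(\log\frac q{2\pi}-\sum_{p\mid q}\frac{\log p}{p-1}\Bigr),
\]
and, for $v\not\equiv0\pmod q$ and $f=q/\gcd(q,v)$,
\[
\sigma(v)=-\frac{\phi}{2q}\frac{\Lambda(f)}{\varphi(f)}+\frac1\phi\sum_{\chi\neq\chi_0}L(1,\chi)A(0,\chi)\sum_c\chi(c)\Bigl(\frac12-\Bigl\{\frac{vc}q\Bigr\}\Bigr).
\]

\begin{defn}\label{defn:constants}
The \emph{bias constants} of the pattern $\bm a$ are
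\[
c_1(\bm a)=\sum_{i=1}^{r-1}\eta(a_i,a_{i+1}),\qquad
c_2(\bm a)=q\sum_{i=1}^{r-1}\langle\sigma\rangle_{a_i,a_{i+1}}+\sum_{\substack{1\leq i<j\leq r\\ j-i\geq2}}\frac{\eta(a_i,a_j)}{j-i-1}.
\]
\end{defn}

Define $R(x)$ by
\[
\pi(x;q,\bm a)=\frac{\li(x)}{\phi^r}\Bigl(1+c_1(\bm a)\frac{\log\log x}{\log x}+\frac{c_2(\bm a)}{\log x}+R(x)\Bigr).
\]
The Main Conjecture of~\cite{LOS} asserts that $R(x)\ll(\log x)^{-7/4}$. We write $\mathrm{GRH}(q)$ for the Riemann hypothesis for all Dirichlet $L$-functions modulo $q$.

\begin{thm}\label{thm:primes}
Let $q\geq3$ and assume $\mathrm{HL}(q)$. For every $r\geq2$ and every pattern $\bm a$ the following hold.
\begin{enumerate}
\item $R(x)\ll(\log x)^{-3/2}$.
\item Under $\mathrm{GRH}(q)$, we have $R(x)\ll(\log x)^{-7/4+\eps}$ for every $\eps>0$.
\item If, in addition to $\mathrm{GRH}(q)$, the non-trivial zeros $\varrho$ of each $L(s,\chi)$ satisfy $|L'(\varrho,\chi)|\gg e^{-|\im\varrho|/2}$, then $R(x)\ll(\log x)^{-7/4}$.
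\item Let $q=4$ and $\bm a=(1,1)$. Then $R(x)$ is not $o((\log x)^{-7/4})$. If the Riemann hypothesis holds and $R(x)\ll(\log x)^{-7/4}$, then all non-trivial zeros of $\zeta$ are simple.
\end{enumerate}
\end{thm}

If the error term in Definition~\ref{defn:HL} is $O(x^{1/2+\eps})$, then its case $|T|=1$ already gives $\mathrm{GRH}(q)$. Thus the square-root form of the Hardy--Littlewood conjecture implies the conjecture of~\cite{LOS} up to the $\eps$ in~(b). By~(d), removing that $\eps$ would prove the simplicity of the zeros. As an example, for $q\in\{3,4\}$ part~(a) reads
\[
\pi(x;q,(a,\pm a))=\frac{\li(x)}4\Bigl(1\mp\frac1{2\log x}\log\frac{2\pi\log x}q+O\bigl((\log x)^{-3/2}\bigr)\Bigr).
\]

\paragraph{Sifted integers, and an unconditional theorem for their distribution}
The same bias is present among the integers that survive a partial sieve, a setting explored numerically by Holt~\cite{Holt}. Define $\pi_y(x;q,\bm a)$ like $\pi(x;q,\bm a)$, with the primes replaced by the positive integers that have no prime factor $p\leq y$.

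\begin{thm}\label{thm:rough}
Let $y$ be sufficiently large in terms of $q$ and $r$, let $x\geq y$ satisfy $y\leq x^{1/(\log\log x)^3}$, and put $H=\prod_{p\leq y}(1-1/p)^{-1}$. Then every pattern $\bm a$ satisfies
\[
\pi_y(x;q,\bm a)=\frac x{\phi^rH}\Bigl(1+c_1(\bm a)\frac{\log H}H+\frac{c_2(\bm a)}H+O(H^{-3/2})\Bigr).
\]
Under $\mathrm{GRH}(q)$ the error term is $O(H^{-7/4+\eps})$.
\end{thm}

Our treatment of the discarded terms resembles the proof by Ru\'e and W\"otzel~\cite{RW} that solution counts of linear systems in a binomial random set are asymptotically normal, which in turn builds on Ruci\'nski~\cite{Rucinski}. They expand a central moment over tuples of solutions in which no member is isolated. They count these tuples by adding one solution at a time, using what it shares with the others to limit the choices. The size of a term is governed by the number of components of the overlap hypergraph, and a solution that must meet a fixed set loses a degree of freedom.

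In our setting the members of a tuple are fractions, and two fractions overlap when their denominators share a prime. The first integer of the pattern plays the role of the fixed set. The rank computations of~\cite{RW} correspond to a spacing argument with relative greatest common divisors, which we take from Bloom and Kuperberg~\cite{BK}. The outcome is Lemma~\ref{lemma:ordered}. For one fixed and two free points in a window of length $M$, it gives the bound $M^\eps$. The classical moment estimates~\cite{MV} only give $M^{1+\eps}$, which would swamp both secondary terms.

\paragraph{Plan of the paper}
Section~\ref{sec:arith} contains the estimates for fractions, ordered sums and pair sums. In Section~\ref{sec:meta} we state Theorem~\ref{thm:meta}, deduce Theorems~\ref{thm:primes} and~\ref{thm:rough}, and prove it by treating three ranges of the order of a moment. Section~\ref{sec:conclusion} lists some remaining questions.

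\section{Arithmetic properties of sums of singular series}\label{sec:arith}

Implied constants may depend on $q$, $r$, $\eps$ and the order of the moment under consideration. The value of $\eps>0$ may change from line to line. We write $e(\alpha)=e^{2\pi i\alpha}$, and $\|\alpha\|$ for the distance from $\alpha$ to $\Z$.

Let $M$ be a large power of two, and let $Q$ be squarefree and coprime to $q$, with
\begin{equation}\label{eq:kappa}
\kappa:=Q/\varphi(Q)\leq(\log M)^3.
\end{equation}
There is no restriction on the size of $Q$. Let $G=Q^{-1}\Z/\Z$, and let $\den(\alpha)$ be the reduced denominator of $\alpha\in G$. For $B_1,\dots,B_k\in[1,M]$ define
\[
\cN(B_1,\dots,B_k)=\sum\ \prod_{i=1}^k\frac{B_i}{\den(\alpha_i)},
\]
where the sum is over $(\alpha_1,\dots,\alpha_k)\in G^k$ with $\sum_i\alpha_i=0$, $\|\alpha_i\|\leq1/B_i$ and $\den(\alpha_i)\geq B_i$. The last condition follows from the previous one if $\alpha_i\neq0$, and both are vacuous if $B_i=1$.

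Part~(a) of the next lemma is a form of the estimate of Montgomery and Vaughan~\cite{MV}. In part~(b), the terms with $\alpha_4=0$ correspond to the count for three fractions in~\cite{BK}.

\begin{lemma}\label{lemma:fractions}
For $k\geq2$ and $B_i\in[1,M]$ we have
\begin{enumerate}
\item $\cN(B_1,\dots,B_k)\ll M^\eps(B_1\cdots B_k)^{1/2}$,
\item $\cN(B_1,B_2,B_3,1)\ll M^\eps\max(B_1,B_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a tuple in the sum and a non-empty $I\subset\{1,\dots,k\}$, let $d_I$ be the product of the primes that divide $\den(\alpha_i)$ exactly when $i\in I$. Since the fractions add up to zero, $d_I=1$ if $|I|=1$, so we only consider $|I|\geq2$. Call $I$ \emph{large} if $d_I>M$, and then put $D_I=M$. Otherwise call $I$ \emph{small}, and let $D_I$ be the power of two with $D_I\leq d_I<2D_I$. The \emph{type} of the tuple records the large sets and all the $D_I$. There are $O(M^\eps)$ types, so we fix one that occurs. Set
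\[
V_i=\prod_{\min I=i}D_I,\qquad U_i=\prod_{\max I=i}D_I,\qquad W_i=\prod_{\substack{I\ni i\\ \min I<i<\max I}}D_I.
\]
From $B_i\leq\min(M,\den(\alpha_i))$ we get $B_i\ll U_iV_iW_i$. We claim that the type contributes
\begin{equation}\label{eq:peeling}
\ll M^\eps\prod_{i=1}^k\Bigl(1+\frac{B_i}{V_i^2W_i}\Bigr).
\end{equation}

First fix $d_I$ for every large $I$. Then, for $i=1,\dots,k$ in turn, choose $\alpha_i$ together with the $d_I$ for the small sets with $\min I=i$. Write $\den(\alpha_i)=u_iv_iw_i$, where $v_i$ is the product of these new $d_I$ and $u_i=\prod_{\max I=i}d_I$. At step $i$ the numbers $u_i$ and $w_i$ are already known. Moreover $v_i\asymp Y_i$, where $Y_i$ is the product of the $D_I$ over the small sets with $\min I=i$.

The denominator of $\alpha_1+\dots+\alpha_i=-(\alpha_{i+1}+\dots+\alpha_k)$ is coprime to $u_i$. Hence, if $\alpha_i\neq\alpha_i'$ are two possible choices at step $i$, then $\den(\alpha_i-\alpha_i')$ divides $v_iv_i'w_i$. It follows that $\|\alpha_i-\alpha_i'\|\gg1/(Y_i^2w_i)$, so there are $O(1+Y_i^2w_i/B_i)$ choices. Each determines $v_i\leq M^{2^k}$, which can be split into the new $d_I$ in $O(M^\eps)$ ways. Including the weight $B_i/\den(\alpha_i)$, step $i$ contributes
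\[
\ll M^\eps\,\frac{Y_i}{u_i}\Bigl(1+\frac{B_i}{Y_i^2w_i}\Bigr).
\]
If a large $d_I$ divides $w_i$, the bracket is at most $2$. Otherwise $Y_i=V_i$ and $w_i\asymp W_i$. The type and the large $d_I$ determine each $u_i$ up to a constant factor, and $\prod_iY_i/u_i\asymp\prod_{I\text{ large}}1/d_I$. As $\sum_{d\mid Q}1/d\leq\kappa$, summing over the large $d_I$ proves~\eqref{eq:peeling}.

The bound~\eqref{eq:peeling} applies to every ordering of the indices. Its $i$-th factor is always at most $2B_i$, and it is $O(1)$ if $V_i\geq U_i$. Reversing the ordering exchanges $U_i$ and $V_i$. The geometric mean of the bounds for an ordering and its reverse therefore gives~(a).

For~(b), we may assume by symmetry that $D_{\{1,3\}}\leq D_{\{2,3\}}$, and we use the ordering $1,3,2,4$. Then $U_1=1$ and $U_3=D_{\{1,3\}}\leq D_{\{2,3\}}\leq V_3$, so the indices $1$ and $3$ contribute $O(1)$. The indices $2$ and $4$ contribute at most $2B_2$ and $2$.
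\end{proof}

\subsection{Ordered sums}\label{ssec:ordered}

Let $n$ be a uniformly random class modulo $Q$. For $u\in\Z$ put $\xi(u)=\kappa\,\one_{\gcd(n+u,Q)=1}$ and $\lambda(u)=\xi(u)-1$. The expansion in Ramanujan sums reads
\begin{equation}\label{eq:fourier}
\xi(u)=\sum_{\alpha\in G}\frac{\mu(\den\alpha)}{\varphi(\den\alpha)}\,e(\alpha(n+u)),
\end{equation}
and $\lambda(u)$ is the same sum over $\alpha\neq0$. The coefficients are at most $\kappa/\den(\alpha)$ in absolute value.

\begin{defn}
Fix an integer $a$. A \emph{segment} is the intersection of a class modulo $q$ with a subinterval of the window $(a,a+M]$. The \emph{ordered sum} of the segments $P_1,\dots,P_k$ is
\[
S(P_1,\dots,P_k)=\sum_{\substack{u_1<\dots<u_k\\ u_i\in P_i}}\lambda(u_1)\cdots\lambda(u_k).
\]
\end{defn}

\begin{lemma}\label{lemma:linear}
Let $1\leq\ell\leq M$, and let $P_1,P_2,P_3$ be segments with $|P_1|,|P_2|\leq\ell$. Then, for every fixed integer $j\geq1$,
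\[
\Exp S(P_1)^{2j}\ll M^\eps\ell^j\qquad\text{and}\qquad\Exp\bigl(\xi(a)S(P_1)S(P_2)S(P_3)\bigr)\ll M^\eps\ell.
\]
\end{lemma}

\begin{proof}
Insert~\eqref{eq:fourier}. Only tuples of fractions with sum zero survive the expectation. A segment $P$ satisfies $|\sum_{u\in P}e(\alpha u)|\leq\min(|P|,1/\|q\alpha\|)$. Multiplication by $q$ is an automorphism of $G$ that preserves denominators, so we may replace $q\alpha$ by $\alpha$. Split the sum according to the powers of two $B_i$ with $B_i\leq\min(\ell,1/\|\alpha_i\|)<2B_i$, using $M$ in place of $\ell$ for $P_3$. The two bounds now follow from the two parts of Lemma~\ref{lemma:fractions}. In the second one, $\alpha_4$ is the fraction coming from $\xi(a)$.
\end{proof}

The second bound does not depend on the length of $P_3$. This is what allows us to impose an ordering.

\begin{lemma}\label{lemma:ordered}
For all segments $P_i$ and every fixed $k\geq1$ we have
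\begin{enumerate}
\item $\Exp|S(P_1,\dots,P_k)|\ll M^{k/2+\eps}$,
\item $\Exp\bigl(\xi(a)S(P_1,P_2,P_3)\bigr)\ll M^{1+\eps}$,
\item $\Exp\bigl(\lambda(a)S(P_1,P_2)\bigr)\ll M^\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an interval \emph{dyadic} if it arises from the window by repeated halving. Write $J^-,J^+$ for the halves of a dyadic interval $J$ with $|J|\geq2$, and $S_J$ for an ordered sum restricted to $J$. For $k\geq2$, sorting tuples by the smallest dyadic interval that contains them gives
\begin{equation}\label{eq:chen}
S_I(P_1,\dots,P_k)=\sum_{J\subset I}\sum_{j=1}^{k-1}S_{J^-}(P_1,\dots,P_j)\,S_{J^+}(P_{j+1},\dots,P_k).
\end{equation}
This is the dyadic use of Chen's identity familiar from rough paths~\cite{Lyons}.

We show by induction on $k$ that every fixed $L^{2m}$ norm of $S_I(P_1,\dots,P_k)$ is $O(M^\eps|I|^{k/2})$. The case $k=1$ is Lemma~\ref{lemma:linear}. For $k\geq2$, the identity~\eqref{eq:chen} and the Cauchy--Schwarz inequality bound the norm by $O(M^\eps\sum_{J\subset I}|J|^{k/2})$, and the sum is $O(|I|^{k/2}\log M)$. This proves~(a).

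For~(b), apply~\eqref{eq:chen} twice. This writes $S(P_1,P_2,P_3)$ as a sum over pairs of dyadic intervals $J'\subsetneq J$. Each term is a product of three sums over single segments, two of which lie in $J'$. By Lemma~\ref{lemma:linear} its contribution is $O(M^\eps|J'|)$, and $\sum_{J'\subsetneq J}|J'|\ll M(\log M)^2$.

For~(c), put $\Psi(\alpha)=\min(M,1/\|\alpha\|)$ and let $\alpha_1+\alpha_2+\alpha_3=0$. We claim that
\begin{equation}\label{eq:kernel}
\sum_{\substack{u_1<u_2\\ u_i\in P_i}}e(\alpha_1u_1+\alpha_2u_2)\ll\sum_{1\leq i<j\leq3}\Psi(q\alpha_i)\Psi(q\alpha_j).
\end{equation}
This is trivial if $\|q\alpha_1\|,\|q\alpha_2\|\leq1/M$ or if a segment is empty. Suppose that $\|q\alpha_1\|>1/M$, the other case being symmetric. The sum over $u_1$ equals
\[
\frac{e(\alpha_1w(u_2))-e(\alpha_1\min P_1)}{e(q\alpha_1)-1},\qquad w(u_2)=\min P_1+q\,|\{u_1\in P_1:u_1<u_2\}|.
\]
We can split $P_2$ into at most three segments, on each of which $w(u_2)$ or $w(u_2)-u_2$ is constant. Summing over $u_2$ gives~\eqref{eq:kernel}.

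Now insert~\eqref{eq:fourier} into~(c). All three fractions are non-zero. Replace $q\alpha_i$ by $\alpha_i$, and split the sum according to the powers of two with $B_i\leq\Psi(\alpha_i)<2B_i$. The right side of~\eqref{eq:kernel} is symmetric, so we may assume $B_1\leq B_2\leq B_3$. The inequality $\|\alpha_1\|\leq\|\alpha_2\|+\|\alpha_3\|$ forces $B_2\ll B_1$. The product of any two values of $\Psi$ is $O(B_2B_3)$. By Lemma~\ref{lemma:fractions}(b), each of the $O((\log M)^3)$ ranges thus contributes
\[
\ll\kappa^3\,\cN(B_1,B_2,B_3,1)/B_1\ll M^\eps B_2/B_1\ll M^\eps.\qedhere
\]
\end{proof}

\subsection{Pair sums}\label{ssec:pairs}

Put $g(h)=\frS_q(\{0,h\})-1$. For a class $v$ modulo $q$ and an integer $d\geq0$, let
\[
T_d(v,H)=\sum_{h\equiv v}g(h)\Bigl(\frac hH\Bigr)^de^{-h/H},\qquad D_v(s)=\sum_{h\equiv v}\frac{g(h)}{h^s},\qquad\zeta(s;v)=\sum_{h\equiv v}\frac1{h^s},
\]
with all sums over $h\geq1$. If $h_0$ is the representative of $v$ in $[1,q]$, then $\zeta(0;v)=\frac12-h_0/q$. The main terms in the next lemma were found in~\cite{LOS}. We include the proof because we need the exact form of the remainder,
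\[
\cE_d(v,H)=\frac1{2\pi i}\int_{\re s=-1/4}D_v(s)\Gamma(s+d)H^s\,ds.
\]

\begin{lemma}\label{lemma:pairs}
For $H\geq1$ and $d\geq1$ we have
\begin{align*}
T_0(v,H)&=-\one_{v=0}\frac\phi{2q}\log H+\sigma(v)-\zeta(0;v)+\cE_0(v,H),\\
T_d(v,H)&=-\one_{v=0}\frac\phi{2q}(d-1)!+\cE_d(v,H).
\end{align*}
For all $d\geq0$ we have $\cE_d(v,H)\ll H^{-1/2}$ and $\partial_H\cE_d(v,H)\ll H^{-5/4}$. The first bound improves to $H^{-3/4+\eps}$ under $\mathrm{GRH}(q)$, and to $H^{-3/4}$ under the assumptions on zeros in Theorem~\ref{thm:primes}(c).
\end{lemma}

\begin{proof}
The factor of $\frS_q(\{0,h\})$ at $p\nmid q$ is $(1-2/p+\one_{p\mid h}/p)(1-1/p)^{-2}$. Expanding the product as a sum over divisors of $h$, and detecting their classes by characters, gives
\begin{equation}\label{eq:Dv}
D_v(s)=\frac1\phi\sum_\chi W(s,\chi)\sum_c\chi(c)\zeta(s;vc)-\zeta(s;v),
\end{equation}
where
\[
W(s,\chi)=\prod_{p\nmid q}\frac{1-2/p+\chi(p)p^{-1-s}}{(1-1/p)^2}=L(s+1,\chi)A(s,\chi)=\frac{L(s+1,\chi)}{L(2s+2,\chi^2)}\tilde A(s,\chi).
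\]
The last equality defines $\tilde A$. For $\re s\geq-7/8$ its Euler factors are $1+O(p^{-9/8})$, so the product converges absolutely and is bounded there. Hence $D_v$ continues meromorphically to this region and has polynomial growth in $\re s\geq-1/2$. The poles at $s=1$ cancel, because $W(1,\chi_0)=1$. The only possible pole in $\re s\geq-1/2$ is therefore $s=0$.

By Mellin inversion, $T_d(v,H)-\cE_d(v,H)$ is the residue of $D_v(s)\Gamma(s+d)H^s$ at $0$. With $\gamma$ denoting Euler's constant,
\[
W(s,\chi_0)=\frac\phi q\Bigl(\frac1s+\gamma+\sum_{p\mid q}\frac{\log p}{p-1}+O(s)\Bigr).
\]
Also, with $f=q/\gcd(q,v)$,
\[
\sum_c\zeta(s;vc)=\frac\phi{\varphi(f)}\Bigl(\frac fq\Bigr)^s\zeta(s)\prod_{p\mid f}(1-p^{-s}).
\]
For $v\neq0$ this vanishes at $0$, with derivative $-\phi\Lambda(f)/(2\varphi(f))$. So $D_v$ is regular at $0$, and $D_v(0)=\sigma(v)-\zeta(0;v)$. For $v=0$ we have $D_0(s)=q^{-s}\zeta(s)(W(s,\chi_0)-1)$. Using $\zeta(s)=-\frac12(1+s\log2\pi)+O(s^2)$ and $\Gamma(s)=1/s-\gamma+O(s)$, we obtain the stated main terms.

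The bound on $\partial_H\cE_d$ follows by differentiating under the integral. For the bounds on $\cE_d$, move the line to $\re s=-1/2$, or under $\mathrm{GRH}(q)$ to $\re s=-3/4+\eps$. In both cases $1/L(2s+2,\chi^2)$ has polynomial growth in the region crossed.

Under the assumptions of Theorem~\ref{thm:primes}(c), move each term of~\eqref{eq:Dv} to $\re s=-7/8$, where the growth is again polynomial by the functional equation. We cross along horizontal segments on which $1/L(2s+2,\chi^2)\ll\exp(O(\log^2|s|))$. These standard bounds follow from~\cite[Chapters 10--13]{MVbook}. The residue at $\varrho/2-1$ is $\ll H^{-3/4}|\varrho|^{O(1)}e^{(1/2-\pi/4)|\im\varrho|}$, which is summable over the zeros.
\end{proof}

\section{The distribution of patterns: the main meta theorem}\label{sec:meta}

For a pattern $\bm a$ put
\[
\cE_{\bm a}(H)=q\sum_{1\leq i<j\leq r}\frac{\langle\cE_{j-i-1}(\cdot,H)\rangle_{a_i,a_j}}{(j-i-1)!},\qquad
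\Phi_{\bm a}(H)=1+\frac{c_1(\bm a)\log H+c_2(\bm a)+\cE_{\bm a}(H)}H.
\]
Lemma~\ref{lemma:pairs} gives $\Phi_{\bm a}'(H)\ll H^{-2}\log H$. We say that a set $\cA\subset\cU$ \emph{shows} $\bm a$ if it contains $a_1$, and its next $r-1$ elements exist and are congruent to $a_2,\dots,a_r$ in this order.

\begin{thm}\label{thm:meta}
Let $H$ be sufficiently large and put $\delta=q/(\phi H)$. Let $\cA$ be a random subset of $\cU$ such that
\begin{equation}\label{eq:corr}
\bigl|\Prob(T\subset\cA)-\delta^{|T|}\frS_q(T)\bigr|\leq\exp\bigl(-(\log H)^{5/2}\bigr)
\end{equation}
for all $T\subset\cU\cap[1,H^{3/2}]$ with $|T|\leq(\log H)^{3/2}$. Then every pattern $\bm a$ satisfies
\[
\Prob(\cA\text{ shows }\bm a)=\delta\phi^{1-r}\bigl(\Phi_{\bm a}(H)+O(H^{-2+\eps})\bigr).
\]
\end{thm}

We deduce the results of the introduction before proving this.

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
Let $Y$ be a multiple of $q$ with $Y\sim x\exp(-(\log\log x)^{11/4})$. Disjoint intervals $(X,X+Y]$ inside $[x/(\log x)^4,x]$ cover all but $O(x/(\log x)^4)$ of the integers up to $x$. In one such interval choose a multiple $n$ of $q$ uniformly at random. Put $\cA=\{u\in\cU:n+u\text{ is prime}\}$ and $H=\log X$.

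Let $T$ be as in Theorem~\ref{thm:meta}. The factors of $\frS_q(T)$ with $p>H^{3/2}$ are at most $1$, so $\delta^{|T|}\frS_q(T)\leq(O(\delta\log H))^{|T|}\leq1$. Applying $\mathrm{HL}(q)$ at $X$ and at $X+Y$ shows that the left side of~\eqref{eq:corr} is
\[
\ll|T|\,\frac YX+\frac xY\exp\bigl(-(\log\log X)^3\bigr),
\]
which is small enough. By Theorem~\ref{thm:meta}, the number of $n$ in the interval for which the pattern starts at $n+a_1$ is
\[
\frac Y{\phi^r\log X}\bigl(\Phi_{\bm a}(\log X)+O((\log x)^{-2+\eps})\bigr).
\]
Since $\log x-\log X\ll\log\log x$, we may replace $\Phi_{\bm a}(\log X)$ by $\Phi_{\bm a}(\log x)$. Summing over the intervals gives
\begin{equation}\label{eq:R}
R(x)=\frac{\cE_{\bm a}(\log x)}{\log x}+O\bigl((\log x)^{-2+\eps}\bigr).
\end{equation}
Parts~(a), (b) and~(c) now follow from Lemma~\ref{lemma:pairs}.

In~(d) we have $\cE_{\bm a}(H)=2(\cE_0(0,H)-\cE_0(2,H))$. Since $g(2h)=g(h)$ when $q=4$,
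\[
D(s):=D_0(s)-D_2(s)=2^{-s}(2^{1-s}-1)\zeta(s)\bigl(W(s,\chi_0)-1\bigr).
\]
An Euler factor of $\tilde A(s,\chi_0)$ can vanish only if $p^{-s}\in\{p,2-p\}$. This is impossible on $\re s=-3/4$, as $p^{3/4}$ is irrational. So if $\varrho$ is a zero of $\zeta$ on the critical line with $\zeta(\varrho/2)\neq0$, then $D$ has a pole at $s_0=\varrho/2-1$ whose order is the multiplicity of $\varrho$. The condition $\zeta(\varrho/2)\neq0$ holds for the lowest zero, and for every zero under the Riemann hypothesis.

By Lemma~\ref{lemma:pairs}, the integral $I(s)=\int_1^\infty\cE_{\bm a}(H)H^{-s-1}dH$ differs from $2\Gamma(s)D(s)$ by a function that is holomorphic away from $0$. If $\cE_{\bm a}(H)=O(H^{-3/4})$, then $I$ is holomorphic for $\re s>-3/4$, and $I(s_0+t)=O(1/t)$ as $t\downarrow0$. Each of the above poles is then simple. If $\cE_{\bm a}(H)=o(H^{-3/4})$, then $I(s_0+t)=o(1/t)$, which contradicts the existence of a pole. Together with~\eqref{eq:R}, this proves~(d).
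\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
Choose a multiple $n$ of $q$ in $[0,x-a_1]$ uniformly at random. Let $\cA$ consist of the $u\in\cU$ such that $n+u$ has no prime factor $p\leq y$. Here $\delta=\prod_{p\leq y,\,p\nmid q}(1-1/p)$. Let $T$ be as in Theorem~\ref{thm:meta}, and put $k=|T|$ and $Z=\sum_{p\leq y}k/p\ll(\log H)^{5/2}$. Inclusion--exclusion over the primes, truncated at $m$ primes (Brun's pure sieve), gives
\[
\Prob(T\subset\cA)=\prod_{p\leq y,\ p\nmid q}\Bigl(1-\frac{\nu_p(T)}p\Bigr)+O\Bigl(\frac{Z^m}{m!}+\frac{(ky)^m}x\Bigr).
\]
The product is $\delta^k\frS_q(T)+O(k^2/y)$. Take $m=\lceil C(\log H)^{5/2}\rceil$ with a large constant $C$. Then $Z^m/m!\leq e^{-m}$. As $H\asymp\log y$, the assumption on $y$ gives $(ky)^m\leq x^{1/2}$. Thus~\eqref{eq:corr} holds, and the result follows from Theorem~\ref{thm:meta} and Lemma~\ref{lemma:pairs}.
\end{proof}

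\subsection{The proof of Theorem~\ref{thm:meta}}

Write $a=a_1$, and let $M$ be the least power of two with $M\geq(r+10)H\log H$. A \emph{configuration} is a tuple $\bm t=(t_1,\dots,t_r)$ with $a=t_1<\dots<t_r\leq a+M$ and $t_i\equiv a_i\pmod q$. Let $\cV(\bm t)$ be the set of elements of $\cU\cap(t_1,t_r)$ that are not entries of $\bm t$. For a random set $\mathcal X\subset\cU$ put
\[
P_{\bm a}(\mathcal X)=\sum_{\bm t}\Prob\bigl(\bm t\subset\mathcal X,\ \cV(\bm t)\cap\mathcal X=\emptyset\bigr).
\]
This is the probability that $\mathcal X$ shows $\bm a$ within $[a,a+M]$. It suffices to prove
\begin{equation}\label{eq:goal}
P_{\bm a}(\cA)=\delta\phi^{1-r}\bigl(\Phi_{\bm a}(H)+O(H^{-2+\eps})\bigr).
\end{equation}
Indeed, $\eta(a,b)$ and $\langle\psi\rangle_{a,b}$ sum to zero over $b$, so the main terms in~\eqref{eq:goal} sum to $\delta$ over $a_2,\dots,a_r$. By~\eqref{eq:corr} with $T=\{a\}$, the event that $a\in\cA$ and no pattern is completed within the window then has probability $O(\delta H^{-2+\eps})$.

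We first replace $\cA$ by a binomial random subset of a randomly sifted set. The use of a finite sieve to handle long inclusion--exclusion sums follows~\cite{BFT,Tao,Freiberg}. Let $z=\exp((\log H)^2)$ and $Q=\prod_{p\leq z,\,p\nmid q}p$, so that~\eqref{eq:kappa} holds. Given the function $\xi$ of Section~\ref{ssec:ordered}, form $\cB$ by including each $u\in\cU$ independently with probability $\delta\xi(u)\leq1$. Then $\Prob(T\subset\cB)=\delta^{|T|}\frS_{q,z}(T)$, where the second subscript restricts the Euler product to $p\leq z$.

If $T\subset[a,a+M]$ has $k$ elements, then $\nu_p(T)=k$ for $p>M$. Hence
\[
\bigl(1-O(k^2/z)\bigr)\frS_{q,z}(T)\leq\frS_q(T)\leq\frS_{q,z}(T)\leq\frS_{q,M}(T).
\]
By the upper bound sieve~\cite[Chapter 3]{MVbook}, any interval of length $M$ contains $O(M/\log M)$ integers free of the primes $p\leq M$ with $p\nmid q$. Now $\frS_{q,M}(T)$ is $(O(\log M))^k$ times the probability that a random translate of $T$ consists of such integers. It follows that
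\[
\mu_k:=\sum_{\substack{T\subset[a,a+M]\\ |T|=k}}\delta^k\frS_{q,M}(T)\leq\frac{(C\log H)^k}{k!}
\]
for all $k$, with $C$ depending only on $q$ and $r$.

Let $K=\lfloor(\log H)^{5/4}\rfloor$. By the Bonferroni inequalities, the term of $P_{\bm a}(\mathcal X)$ indexed by $\bm t$ differs from
\[
\sum_{J\subset\cV(\bm t),\ |J|<K-r}(-1)^{|J|}\,\Prob(\bm t\cup J\subset\mathcal X)
\]
by at most the sum of these probabilities over $|J|=K-r$. A set of size $k$ can be written as $\bm t\cup J$ in at most $k^r$ ways. Using this for both $\cA$ and $\cB$, we get
\begin{equation}\label{eq:transfer}
P_{\bm a}(\cA)-P_{\bm a}(\cB)\ll K^r\mu_K+\frac{K^{r+2}}z\sum_{k\leq K}\mu_k+K^r(M+2)^Ke^{-(\log H)^{5/2}}\ll H^{-3}.
\end{equation}

Next we expand $P_{\bm a}(\cB)$ in moments. For complex $s$ put $\theta_u=\delta(1+s\lambda(u))$, and define the random polynomial
\[
F(s)=\sum_{\bm t}\prod_{i=2}^r\theta_{t_i}\prod_{u\in\cV(\bm t)}(1-\theta_u)=\sum_{k\geq0}F_ks^k.
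\]
Then $0\leq F(1)\leq1$ and $P_{\bm a}(\cB)=\delta\Exp(\xi(a)F(1))$. The coefficients are
\begin{equation}\label{eq:Fk}
F_k=\sum_{\bm t}\delta^{r-1}(1-\delta)^{|\cV(\bm t)|}\sum_{\substack{J\subset\cU\cap(a,t_r]\\ |J|=k}}\Bigl(\frac{-\delta}{1-\delta}\Bigr)^{|J\cap\cV(\bm t)|}\prod_{u\in J}\lambda(u).
\end{equation}

\begin{lemma}\label{lemma:structure}
For fixed $k\geq1$, the coefficient $F_k$ is a linear combination of ordered sums of $k$ segments. The coefficients of this combination are deterministic, and their absolute values sum to $O(H^{-k+\eps})$.
\end{lemma}

\begin{proof}
In~\eqref{eq:Fk}, fix which of $t_2,\dots,t_r$ belong to $J$, say $j$ of them. Also fix the relative order of the points of $\bm t$ and $J$, and the classes modulo $q$ of the points of $J$. There are $O(1)$ such choices. Then fix the values of the other $r-1-j$ entries, in at most $M^{r-1-j}$ ways. The points $u_1<\dots<u_k$ of $J$ now range over segments, subject only to their ordering.

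The factor $(1-\delta)^{|\cV(\bm t)|}$ is constant if $t_r\notin J$. Otherwise it is a bounded decreasing function of $u_k=t_r$, and partial summation removes it by shortening the last segment. The total weight is $\ll\delta^{r-1+k-j}M^{r-1-j}\ll\delta^k(\log H)^r$.
\end{proof}

We estimate $\Exp(\xi(a)F_k)$ in three ranges of $k$.

\subsubsection{Case 1: $k\geq4$.}

Put $k_0=4r+12$. For $4\leq k\leq k_0$, Lemmas~\ref{lemma:structure} and~\ref{lemma:ordered}(a) give
\[
\Exp(\xi(a)F_k)\ll\kappa H^{-k+\eps}M^{k/2+\eps}\ll H^{-2+\eps}.
\]

The terms with $k>k_0$ are treated together. Call $\xi$ \emph{good} if $|S(P)|\leq H^{3/4}$ for all $O(M^2)$ segments $P$. By Lemma~\ref{lemma:linear} with a large $j$ and Markov's inequality, $\xi$ is good with probability $1-O(H^{-3})$.

Suppose that $\xi$ is good and $|s|=H^{1/4}$. Then $|\theta_u|\ll\kappa H^{-3/4}$. For every $\bm t$ we have $\sum_{u\in\cV(\bm t)}|\theta_u|^2\ll1$ and $\re\sum_{u\in\cV(\bm t)}\theta_u\geq-O(1)$. Since $|1-\theta|\leq\exp(-\re\theta+|\theta|^2/2)$, it follows that $F(s)\ll M^r$. Cauchy's estimate now gives
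\[
\sum_{k>k_0}|F_k|\ll M^rH^{-k_0/4}\ll H^{-2}.
\]
If $\xi$ is not good, we write $\sum_{k>k_0}F_k=F(1)-\sum_{k\leq k_0}F_k$. This is $O(H^\eps)$, by Lemma~\ref{lemma:structure} and the trivial bound $(\kappa M)^k$ for an ordered sum. Altogether,
\[
\sum_{k\geq4}\Exp(\xi(a)F_k)\ll H^{-2+\eps}.
\]

\subsubsection{Case 2: $k=3$.}

Here the argument of Case~1 only gives $H^{-3/2+\eps}$. Using Lemma~\ref{lemma:ordered}(b) instead, we obtain
\[
\Exp(\xi(a)F_3)\ll H^{-3+\eps}M^{1+\eps}\ll H^{-2+\eps}.
\]

\subsubsection{Case 3: $k\leq2$.}

Write $\xi(a)=1+\lambda(a)$. We have $\Exp\lambda(u)=0$, and Lemmas~\ref{lemma:structure} and~\ref{lemma:ordered}(c) give $\Exp(\lambda(a)F_2)\ll H^{-2+\eps}$. With the previous cases, this yields
\begin{equation}\label{eq:pairsonly}
\delta^{-1}P_{\bm a}(\cB)=F_0+\Exp(\lambda(a)F_1)+\Exp F_2+O(H^{-2+\eps}).
\end{equation}
Only pair correlations remain, and our last task is to evaluate them.

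For $a\leq u<u'\leq a+M$ we have $\Exp(\lambda(u)\lambda(u'))=g(u'-u)+O(\kappa/z)$, and this error is negligible. Having replaced the correlations by $g$, we drop the condition $t_r\leq a+M$. By~\eqref{eq:Fk} and $g(h)\ll h$, this costs $O(\sum_{h>M}h^{r+3}e^{-h/H})=O(H^{-2})$.

Let $\mathcal C$ consist of $a$ and a binomial random subset of $\cU\cap(a,\infty)$ with density $\delta$. Let $P$ be the probability that $\mathcal C$ shows $\bm a$. Write $\partial_u$ for the derivative in the inclusion probability of $u$, that is, the difference between conditioning on $u\in\mathcal C$ and on $u\notin\mathcal C$. The main term of~\eqref{eq:pairsonly} has become $P+\Sigma$, where
\[
\Sigma=\delta\sum_{u>a}g(u-a)\,\partial_uP+\delta^2\sum_{a<u<u'}g(u'-u)\,\partial_u\partial_{u'}P.
\]
Here and below $u,u'$ range over $\cU$, and all sums converge absolutely.

Let $m(c,c')\in\{1,\dots,\phi\}$ be the number of steps along $\cU$ from an integer of class $c$ to the next integer of class $c'$. The first element of $\mathcal C$ after a position of class $c$ has class $c'$ with probability
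\[
\tau(c,c')=\frac{\delta(1-\delta)^{m(c,c')-1}}{1-(1-\delta)^\phi}=\frac1\phi\Bigl(1+\delta\Bigl(\frac{\phi+1}2-m(c,c')\Bigr)+O(\delta^2)\Bigr).
\]
Put $\Pi_{i,j}=\prod_{l=i}^{j-1}\tau(a_l,a_{l+1})$. Then
\begin{equation}\label{eq:P}
P=\Pi_{1,r}=\phi^{1-r}\Bigl(1+\delta\sum_{i=1}^{r-1}\Bigl(\frac{\phi+1}2-m(a_i,a_{i+1})\Bigr)+O(\delta^2)\Bigr).
\end{equation}

Let $p_{i,j}(u,u')$ be the probability that $\mathcal C$ has exactly $j-i-1$ elements in $(u,u')$, and that their classes are $a_{i+1},\dots,a_{j-1}$ in this order. The status of $u'$ matters only if the pattern has neither failed nor been completed before $u'$. If exactly $j-1$ entries have been matched by then, including $u'$ rather than excluding it changes the probability of success by $(\one_{u'\equiv a_j}-\tau(u',a_j))\Pi_{j,r}$. Accordingly, for $u$ of class $c$ define
\[
\Omega_i(c)=\sum_{j=i+1}^r\Pi_{j,r}\sum_{u'>u}g(u'-u)\,p_{i,j}(u,u')\bigl(\one_{u'\equiv a_j}-\tau(u',a_j)\bigr),
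\]
so that $\Omega_r=0$. The first sum in $\Sigma$ is $\Omega_1(a_1)$. In the second, we condition on the number $i$ of entries matched before $u$, and obtain
\[
\sum_{i=1}^{r-1}\sum_{u>a}p_{1,i+1}(a,u)\bigl(\one_{u\equiv a_{i+1}}\Omega_{i+1}(u)-\Omega_i(u)\bigr).
\]
Considering the position of the $(i+1)$-th element of $\mathcal C$ shows that $\delta\sum_{u\equiv c}p_{1,i+1}(a,u)=\Pi_{1,i}\tau(a_i,c)$. Therefore
\begin{equation}\label{eq:Sigma}
\Sigma=\delta\sum_{i=1}^{r-1}\Pi_{1,i}\sum_c\bigl(\one_{c=a_i}-\tau(a_i,c)\bigr)\Omega_i(c).
\end{equation}

Fix the classes $c,c'$ of $u,u'$, and put $h=u'-u$ and $d=j-i-1$. The number $N=|\cU\cap(u,u']|$ differs from $\phi h/q$ by a constant. Counting the ways to place $d$ points in the required classes gives
\[
p_{i,j}(u,u')=\delta^d(1-\delta)^{N-1-d}\binom{\ell+d}d,\qquad\ell=\frac{N-N_0}\phi,
\]
where $N_0$ is the sum of $m$ over the $d+1$ consecutive pairs of $c,a_{i+1},\dots,a_{j-1},c'$. The integer $\ell$ is at least $-d$, so the binomial coefficient is a polynomial in $\ell$ throughout its range. Define $H'$ by $e^{-1/H'}=(1-\delta)^{\phi/q}$, so that $H'=H+O(1)$. Then, for all positive $h\equiv c'-c$,
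\[
p_{i,j}(u,u')=e^{-h/H'}\sum_{l=0}^d\beta_l\Bigl(\frac h{H'}\Bigr)^l.
\]
The $\beta_l$ do not depend on $h$. They satisfy $\beta_d=\phi^{-d}/d!+O(\delta)$ and $\beta_l=O(\delta)$ for $l<d$.

We substitute this into~\eqref{eq:Sigma}. Since $\tau=1/\phi+O(\delta)$, $T_l(v,H')\ll\log H$ and $\delta\phi=q/H$, we get
\[
\Sigma=\phi^{1-r}\,\frac qH\sum_{1\leq i<j\leq r}\frac{\langle T_{j-i-1}(\cdot,H')\rangle_{a_i,a_j}}{(j-i-1)!}+O\Bigl(\frac{\log H}{H^2}\Bigr).
\]
By Lemma~\ref{lemma:pairs} we may replace $H'$ by $H$. That lemma and the identity $-\frac\phi2\langle\one_{v=0}\rangle_{a,b}=\eta(a,b)$ then give
\begin{equation}\label{eq:Sigmafinal}
\Sigma=\phi^{1-r}\Bigl(\Phi_{\bm a}(H)-1-\delta\phi\sum_{i=1}^{r-1}\langle\zeta(0;\cdot)\rangle_{a_i,a_{i+1}}\Bigr)+O\Bigl(\frac{\log H}{H^2}\Bigr).
\end{equation}

Finally, the function $E(u)=|\cU\cap[1,u]|-\phi u/q$ has period $q$. If $h_0\in[1,q]$ represents $c'-c$, then $m(c,c')=\phi h_0/q+E(c')-E(c)$. The double sum defining $\langle\cdot\rangle_{a,b}$ annihilates functions of $c$ alone and of $c'$ alone, and every row and column of $m$ has mean $(\phi+1)/2$. Hence
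\[
\phi\,\langle\zeta(0;\cdot)\rangle_{a,b}=\frac{\phi+1}2-m(a,b).
\]
The sums over $i$ in~\eqref{eq:P} and~\eqref{eq:Sigmafinal} therefore cancel, leaving $P+\Sigma=\phi^{1-r}\Phi_{\bm a}(H)+O(H^{-2}\log H)$. Together with~\eqref{eq:transfer} and~\eqref{eq:pairsonly}, this proves~\eqref{eq:goal} and Theorem~\ref{thm:meta}.\hfill$\square$

\section{Concluding remarks}\label{sec:conclusion}

We have shown that the correlations discarded in~\cite{LOS} change the frequency of a pattern by only $O(H^{-2+\eps})$, where $H$ is the mean gap. Both secondary terms, and also the oscillation of order $H^{-7/4}$ caused by zeros of $L$-functions, come from pairs alone. For the primes the result remains conditional on $\mathrm{HL}(q)$, and nothing here bears on that hypothesis itself.

Lemke Oliver and Soundararajan also predict that $(a_1,\dots,a_r)$ and $(-a_r,\dots,-a_1)$ occur equally often, up to an error $O(x^{1/2+\eps})$. Our argument does not reach this precision, because it truncates the inclusion--exclusion and adds the errors of the individual tuples in absolute value.

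Two extensions seem natural. One is to let $q$ or $r$ grow with $x$, which would require tracking the constants in Lemmas~\ref{lemma:fractions} and~\ref{lemma:structure}. The other is the analogous conjecture of David, Devin, Nam and Schlitt~\cite{DDNS} for consecutive sums of two squares, where the denominators in Lemma~\ref{lemma:fractions} would no longer be squarefree.

\end{document}
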